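\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,array}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\Rich}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\bv}{\mathbf v}
\newcommand{\bn}{\mathbf n}
\newcommand{\be}{\mathbf e}
\newcommand{\bp}{\mathbf p}
\newcommand{\PSPACE}{\mathsf{PSPACE}}
\newcommand{\PP}{\mathsf{PP}}
\newcommand{\GapP}{\mathsf{GapP}}
\DeclareMathOperator{\Ext}{Ext}
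\DeclareMathOperator{\ext}{ext}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\title[Extensions between Verma modules]{Computing extensions between Verma modules is PSPACE-complete}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that computing the dimensions of the extension groups between Verma modules for $\mathfrak{sl}_N(\CC)$ is $\PSPACE$-complete, and that their sum is $\PSPACE$-hard to approximate within a factor of $2^{N^{1-\epsilon}}$. So, unless $\PP=\PSPACE$, the Gabber--Joseph formula cannot be repaired by any signed count of subexpressions. The proof rests on a universality theorem: up to a torus factor, the cluster variety of any bipartite graph is an open Richardson variety of type $A$. We also deduce that the cohomology of these Richardson varieties has torsion at every prime and that $\widetilde R$-polynomials of symmetric groups need not be unimodal.
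\end{abstract}

\maketitle

\section{Introduction}

Let $\underline s=(s_1,\ldots,s_l)$ be a reduced expression of a permutation $w\in S_N$, and let $u\le w$. The {\it subexpressions} of $\underline s$ with target $u$ are the words $\underline\epsilon\in\{0,1\}^l$ for which $s_1^{\epsilon_1}\cdots s_l^{\epsilon_l}=u$. We call $i$ a {\it descent} of $\underline\epsilon$ if right multiplication by $s_i$ shortens $s_1^{\epsilon_1}\cdots s_{i-1}^{\epsilon_{i-1}}$, and we call $\underline\epsilon$ {\it distinguished} if $\epsilon_i=1$ at each descent. Let $r_k(u,w)$ be the number of distinguished subexpressions with target $u$ and $k$ descents, and let $d=\ell(w)-\ell(u)$. Deodhar~\cite{Deodhar} cut the {\it open Richardson variety}
$$
\Rich_{u,w}=(BwB\cap B^-uB)/B
$$
into locally closed pieces $(\CC^\times)^{d-2k}\times\CC^k$, one for each distinguished subexpression. Counting the pieces gives the polynomials $R_{u,w}=\sum_kr_k(u,w)q^k(q-1)^{d-2k}$ and $\widetilde R_{u,w}=\sum_kr_k(u,w)q^{d-2k}$ of Kazhdan--Lusztig theory.

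The way in which the pieces are attached to each other has a meaning in representation theory. Let $M_w$ be the Verma module for $\mathfrak{sl}_N(\CC)$ with highest weight $-w\rho-\rho$, and let
$$
\ext^i(u,w)=\dim\Ext^i_{\cO}(M_u,M_w),\qquad \ext(u,w)=\sum_i\ext^i(u,w).
$$
The numbers $\ext^i(u,w)$ are the Betti numbers of $\Rich_{u,w}$ (Proposition~\ref{prop:ext}). For example, take $N=3$, $u=1$ and the longest element $w$. There are two subexpressions, $(0,0,0)$ and $(1,0,1)$. Their pieces make up the variety $\{(x,x')\in\CC^2\mid xx'\ne1\}\times\CC^\times$, with Betti numbers $1,2,2,1$, and $R_{u,w}=q^3-2q^2+2q-1$.

The work of Gabber and Joseph~\cite{GJ} of 1981 suggested that the numbers $\ext^i(u,w)$ are always the coefficients of $R_{u,w}$ up to sign. Boe~\cite{Boe} refuted this, and finding the correct answer has remained a well-known open problem, see~\cite{KM},~\cite{GL}. Our main result determines its complexity.

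\begin{Theorem}\label{theorem:main}
Computing $\ext^i(u,w)$ from $i$ and $u,w\in S_N$ is $\PSPACE$-complete. More precisely:
\begin{enumerate}
\item[(i)] The number $\ext^i(u,w)$ can be computed in space polynomial in $N$.
\item[(ii)] Let $\mathcal L$ be a language in $\PSPACE$ and $0<\epsilon<1$. From a word $\omega$, one can compute in polynomial time permutations $u\le w$ in some $S_N$ and a positive integer $h$ such that
$$
\omega\in\mathcal L\;\Rightarrow\;\ext(u,w)<h,\qquad
\omega\notin\mathcal L\;\Rightarrow\;\ext(u,w)>2^{N^{1-\epsilon}}h.
$$
\end{enumerate}
\end{Theorem}

Let us say that a function has a {\it signed counting formula} if it is a sum of signs over objects of polynomial size, where the objects can be recognized and the signs found in polynomial time. The coefficients of $R$-polynomials and of Kazhdan--Lusztig polynomials have such formulas. The property is preserved by sums over permutations or subexpressions and by products of polynomially many factors (Section~\ref{Complexity}).

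\begin{Corollary}\label{cor:formula}
If $\ext^i(u,w)$ has a signed counting formula, then $\PP=\PSPACE$.
\end{Corollary}

This equality would collapse the counting hierarchy and is generally believed to be false. Subject to that belief, the problem of finding a general formula of Kazhdan--Lusztig type for $\ext^i(u,w)$ has a negative solution. The same holds in types $B$, $C$ and $D$, as their flag varieties contain all the Richardson varieties of type $A$. Our results do not exclude formulas for special families or for a fixed $i$.

The geometric reason for Theorem~\ref{theorem:main} is the following. For a finite simple graph $\Gamma$ with vertex set $I\ne\varnothing$ and adjacency relation $\sim$, let
$$
X_\Gamma=\Big\{(x_i,x'_i)_{i\in I}\in(\CC^2)^I\;\Big|\;x_ix'_i\ne\prod_{j\sim i}x_j\text{ for all }i\in I\Big\}.
$$
If $\Gamma$ is bipartite, this is the cluster variety with principal coefficients for the orientation of $\Gamma$ from one part to the other, in the presentation of~\cite{BFZ}.

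\begin{Theorem}\label{theorem:universal}
Let $\Gamma$ be a bipartite graph with $a$ vertices and $b$ edges. One can compute in polynomial time permutations $u\le w$ in $S_{4a+2b}$ such that
$$
\Rich_{u,w}\cong X_\Gamma\times(\CC^\times)^{2a+3b}.
$$
\end{Theorem}

These varieties in turn see the homology of all simplicial complexes. For a field $\Bbbk$, we write $\beta(X;\Bbbk)$ for the total dimension of $H^*_c(X;\Bbbk)$, and $\tilde\beta(K;\Bbbk)$ for the total dimension of the reduced homology of a complex $K$.

\begin{Theorem}\label{theorem:betti}
Let a simplicial complex $K$ be given by a list of non-faces. One can compute in polynomial time permutations $u\le w$ and an integer $c$ such that, for every field $\Bbbk$,
$$
\big|\,2^{-c}\beta(\Rich_{u,w};\Bbbk)-\tilde\beta(K;\Bbbk)\,\big|<\tfrac12.
$$
\end{Theorem}

A short list of non-faces can define a complex with exponentially many faces, and this is enough to encode a computation in polynomial space. Theorems~\ref{theorem:universal} and~\ref{theorem:betti} also have consequences that do not involve complexity classes.

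\begin{Corollary}\label{cor:torsion}
For every prime $p$, some $H^*(\Rich_{u,w};\ZZ)$ has $p$-torsion. Moreover, there is a constant $C$ with the following property. For every integer $q\ge2$, there are $u\le w$ in $S_N$, where $N\le C(\log_2q)^C$, such that $H^*(\Rich_{u,w};\ZZ)$ has $p$-torsion for all primes $p$ dividing $2^q-1$.
\end{Corollary}

Thus any prime $p$ occurs in rank polynomial in $\log p$, and a Mersenne prime occurs in rank polynomial in $\log\log p$.

\begin{Corollary}\label{cor:unimodal}
For the permutations of Theorem~\ref{theorem:universal}, the number $r_k(u,w)$ equals the number of independent $k$-element sets of $\Gamma$. Hence the sequence $r_0(u,w),r_1(u,w),\ldots$ need not be unimodal.
\end{Corollary}

Brenti~\cite{Brenti} conjectured that this sequence is log-concave, and Gaetz~\cite{Gaetz} recently found a counterexample. Corollary~\ref{cor:unimodal} shows that the weaker property fails as well.

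Our starting point was the paper of Shchigolev~\cite{Shchigolev}. He joins the subexpressions with a given target into a graph, proves that it is connected, finds generators of its cycle space, and asks whether the cycles produce torsion for Bott--Samelson resolutions. Behind this lies a general question: how much information is contained in the way subexpressions fit together, beyond what is obtained by counting them? We study this question for Deodhar's pieces. The torsion of Corollary~\ref{cor:torsion} is therefore different from the torsion in intersection cohomology, which is the kind meant in~\cite{Shchigolev} and which Williamson~\cite{Williamson} showed to grow at least exponentially.

The known formulas for $\ext^i(u,w)$ concern special degrees or special pairs. The top degree is due to Carlin~\cite{Carlin} and the next one to Barkley, Gaetz and Lam~\cite{BGL}. Ko and Mazorchuk~\cite{KM} settled the case of $\mathfrak{sl}_4$ and gave upper bounds in general. Galashin and Lam~\cite{GL} expressed these groups through link homology and obtained rational $q,t$-Catalan numbers for one family. Richardson varieties are known to be cluster varieties~\cite{CGGLSS},~\cite{GLSS}. Theorem~\ref{theorem:universal} goes in the opposite direction, and its proof uses no cluster theory. Lam and Speyer~\cite{LS1},~\cite{LS2} studied the cohomology of acyclic cluster varieties and related it to independence complexes by a spectral sequence. That work suggested Theorem~\ref{theorem:betti}, although our argument is different. Computing Betti numbers is known to be $\PSPACE$-hard for arbitrary complex varieties (Scheiblechner~\cite{Scheiblechner}) and for clique complexes (Rudolph~\cite{Rudolph}). We need a version for the total Betti number and prove it directly.

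Theorem~\ref{theorem:universal} is proved in Section~\ref{Flags}. We build a flag by successive refinements, using four moves in spaces of dimension at most four. One move factors a coordinate into a product, and another forces two coordinates to be proportional. In Section~\ref{Betti}, we prove Theorem~\ref{theorem:betti} by replacing each vertex of a graph with many copies, so that one closed subvariety carries almost all the cohomology. Section~\ref{Main} encodes computations by mapping tori and completes the proof of Theorem~\ref{theorem:main}.

\section{Basics}

\subsection{Complexity}\label{Complexity}
We write $[n]=\{1,\ldots,n\}$. Permutations are given in one-line notation, and the rank $N$ is a part of the input. For the standard complexity classes, see~\cite{AB}.

The functions with a signed counting formula form the class $\GapP$ of differences of two $\#\mathsf P$ functions. It is closed under substitutions computable in polynomial time, under uniform sums of exponentially many terms, and under uniform products of polynomially many terms. A language belongs to $\PP$ if and only if it has the form $\{\omega\mid g(\omega)>0\}$ with $g\in\GapP$. These facts are proved in~\cite{FFK}. The coefficients of $R$-polynomials lie in $\GapP$ by Deodhar's formula. Those of Kazhdan--Lusztig polynomials do too, since their defining recursion unfolds to a signed sum, over Bruhat chains, of products of coefficients of $R$-polynomials.

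\subsection{Betti numbers}\label{Total}
Varieties are complex, reduced and possibly reducible. When the field $\Bbbk$ is fixed, we omit it from the notation. By the K\"unneth formula, $\beta(X\times Y)=\beta(X)\beta(Y)$. If $Z\subset X$ is closed, then the long exact sequence gives
\begin{equation}\label{eq:les}
|\beta(X)-\beta(Z)|\le\beta(X\setminus Z).
\end{equation}
Consequently, $\beta(X)\le\sum_k\beta(X_k)$ for any partition $X=X_1\sqcup\cdots\sqcup X_r$ in which all the unions $X_1\cup\cdots\cup X_k$ are closed.

The surface
$$
\cA=\{(x,x')\in\CC^2\mid xx'\ne1\}
$$
is the complement of a closed copy of $\CC^\times$ in $\CC^2$. So $H^k_c(\cA)$ is one-dimensional for $k=2,3,4$ and zero otherwise. Over any field, we have
\begin{equation}\label{eq:34}
\beta(\CC)=1,\qquad\beta(\cA)=3,\qquad\beta\big((\CC^\times)^2\big)=4.
\end{equation}
Section~\ref{Betti} is based on the inequality between the last two numbers.

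\subsection{Simplicial complexes}
A {\it list of non-faces} consists of a set $[n]$, where $n\ge1$ is written in unary, and nonempty subsets $\nu_1,\ldots,\nu_m\subset[n]$. It defines the complex
$$
K=\{\sigma\subset[n]\mid\nu_j\not\subset\sigma\text{ for all }j\}.
$$
Its reduced homology is the homology of the augmented chain complex, which has one basis vector for each $\sigma\in K$, including $\varnothing$. In particular, $\tilde\beta(K)\le2^n$.

\subsection{Richardson varieties and Verma modules}
Let $B$ and $B^-$ be the groups of upper and lower triangular matrices in $\mathrm{GL}_N(\CC)$. The variety $\Rich_{u,w}$ is nonempty if and only if $u\le w$, and then it is smooth and irreducible of dimension $\ell(w)-\ell(u)$. For block sums of permutations, we have
\begin{equation}\label{eq:block}
\Rich_{u\oplus u',\,w\oplus w'}\cong\Rich_{u,w}\times\Rich_{u',w'}.
\end{equation}
We use two known descriptions of the extension groups.

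\begin{proposition}\label{prop:ext}
For $u\le w$, we have $\Ext^i_\cO(M_u,M_w)\cong H_c^{i+\ell(w)-\ell(u)}(\Rich_{u,w};\CC)$.
\end{proposition}

This is~\cite[Proposition~4.2.1]{RSW}, combined with the description of the principal block of $\cO$ by perverse sheaves in~\cite[Sections~3.3 and~3.5]{BGS}. See also~\cite{GL},~\cite{BGL}. In particular, $\ext^i(u,w)=0$ for $i>\binom N2$.

\begin{proposition}[Delorme, see {\cite[Section~6.15]{Humphreys}}]\label{prop:delorme}
Let $\mathfrak n$ be the Lie algebra of strictly upper triangular matrices. Then $\Ext^i_\cO(M_u,M_w)$ is isomorphic to the subspace of weight $-u\rho-\rho$ in $H^i(\mathfrak n,M_w)$.
\end{proposition}

\section{Spaces with two flags}\label{Flags}

\subsection{Positions}
A {\it biflagged space} is a finite-dimensional complex vector space $G$ with two complete flags $E_\bullet$ and $E'_\bullet$, indexed by dimension. The flags need not be opposite. The {\it position} of a subspace $P\subset G$ is the pair of sets
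$$
J(P)=\{k\mid P\cap E_k\ne P\cap E_{k-1}\},\qquad J'(P)=\{k\mid P\cap E'_k\ne P\cap E'_{k-1}\}.
$$
Both have $\dim P$ elements. When we prescribe a position, we allow any two subsets of $[\dim G]$ of equal size, even if no subspace has this position.

For $P\subset Q\subset G$, the distinct spaces among $(Q\cap E_k+P)/P$ form a complete flag in $Q/P$. Its steps are indexed by $J(Q)\setminus J(P)$. The same applies to $E'_\bullet$, so $Q/P$ is a biflagged space.

\begin{lemma}\label{lemma:refine}
Let $P\subset T\subset Q\subset G$. With the above indexing, the position of $T/P$ in $Q/P$ is $(J(T)\setminus J(P),\,J'(T)\setminus J'(P))$. The flags induced on any subquotient of $Q/P$ from $Q/P$ and from $G$ coincide.
\end{lemma}
\begin{proof}
By the modular law, $T\cap(Q\cap E_k+P)=T\cap E_k+P$. The quotient of this space by $P$ has dimension $\dim(T\cap E_k)-\dim(P\cap E_k)$. Both claims follow from these equalities and their analogues for $E'_\bullet$.
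\end{proof}

A {\it chain} in $G$ is a sequence $0=F_0\subset F_1\subset\cdots\subset F_r=G$, with repetitions allowed. Its {\it factors} are the biflagged spaces $F_k/F_{k-1}$. A {\it stratum} is the set of all chains of a given length whose members have prescribed positions. Suppose that we start with a stratum and refine one factor of each chain in all possible ways, with fixed positions inside that factor. By Lemma~\ref{lemma:refine}, the resulting chains again form a stratum.

\subsection{Ordered sums}
The {\it ordered sum} $G_1\boxplus G_2$ of biflagged spaces is the space $G_1\oplus G_2$ with the following flags. The first flag consists of the spaces $E_k(G_1)$ followed by the spaces $G_1+E_k(G_2)$. The second consists of the spaces $E'_k(G_2)$ followed by the spaces $G_2+E'_k(G_1)$. This operation is associative.

We write $\CC^N$ for the ordered sum of $N$ lines. Its flags are the standard flag and the opposite one. The stratum of complete flags $F_\bullet$ in $\CC^N$ defined by
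\begin{equation}\label{eq:rich}
J(F_k)=\{w(1),\ldots,w(k)\},\qquad J'(F_k)=\{N+1-u(1),\ldots,N+1-u(k)\}
\end{equation}
is $\Rich_{u,w}$.

\begin{lemma}\label{lemma:sum}
Let positions $(J_1,J'_1)$ in $G_1$ and $(J_2,J'_2)$ in $G_2$ be prescribed. The subspaces of $G_1\boxplus G_2$ with position
$$
\big(J_1\cup(J_2+\dim G_1),\;J'_2\cup(J'_1+\dim G_2)\big)
$$
are exactly the sums $P_1\oplus P_2$, where $P_1\subset G_1$ and $P_2\subset G_2$ have the prescribed positions. Moreover,
$$
(Q_1\oplus Q_2)/(P_1\oplus P_2)=Q_1/P_1\boxplus Q_2/P_2
$$
whenever $P_k\subset Q_k\subset G_k$ for $k=1,2$.
\end{lemma}
\begin{proof}
Let $P$ have the indicated position. The space $G_1$ belongs to the first flag and $G_2$ belongs to the second. Hence $\dim(P\cap G_1)=|J_1|$ and $\dim(P\cap G_2)=|J'_2|=|J_2|$. These numbers add up to $\dim P$, so $P=(P\cap G_1)\oplus(P\cap G_2)$. For a subspace that splits in this way, the intersections with both flags can be computed in each summand separately. This gives all the claims.
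\end{proof}

Therefore, if we are given strata of chains of the same length in $G_1,\ldots,G_m$, then the termwise sums form a stratum in $G_1\boxplus\cdots\boxplus G_m$. It is in bijection with the product of the given strata. By first repeating some members of the chains, we can interleave their factors in any way that keeps the order within each chain. Factors of different chains may also be put at the same place, where they form an ordered sum.

\subsection{Four moves}\label{Moves}
For $(\lambda,f)\in\CC^2\setminus\{0\}$, let $\Pi(\lambda,f)$ be the biflagged plane with basis $\bv,\bn$ and flags
$$
E_1=\CC\bv,\qquad E'_1=\CC\bv',\qquad\text{where }\bv'=\lambda\bv+f\bn.
$$
Its flags coincide if and only if $f=0$. Note that $\Pi(0,1)=\CC^2$.

\begin{lemma}\label{lemma:moves}
For each row of the following table, one can prescribe positions, independent of $\lambda,f,\mu,g$, with the following property. The corresponding stratum in the given space is in bijection with the set of values of the parameters that satisfy the condition. Its chains have the listed factors, from bottom to top, with respect to bases that depend polynomially on all the variables.

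\begin{center}
\small
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|c|c|c|c|c|}
\hline
{\rm move}&{\rm space}&{\rm factors}&{\rm parameters}&{\rm condition}\\
\hline
{\rm(M)}&$\CC\boxplus\Pi(\lambda,f)$&$\CC,\ \Pi(f,\lambda+zf)$&$z\in\CC,\ c\in\CC^\times$&{\rm none}\\
{\rm(P)}&$\CC\boxplus\Pi(\lambda,f)\boxplus\CC$&$\Pi(\lambda,g),\ \Pi(\lambda,h)$&$g,h\in\CC,\ c\in\CC^\times$&$gh=f$\\
{\rm(C)}&$\Pi(\lambda,f)\boxplus\Pi(\mu,g)$&$\CC,\ \Pi(\lambda\mu,f),\ \CC$&$c,d\in\CC^\times$&$g=df$\\
{\rm(T)}&$\Pi(\lambda,f)$&$\CC,\ \CC$&{\rm none}&$f\ne0$\\
\hline
\end{tabular}
\end{center}
\end{lemma}

The letters stand for mutation, product, comparison and termination.

\begin{proof}
{\it Move} (M). Let $\be$ span the first summand. We take the lines $L$ with position $(\{3\},\{3\})$, that is, the lines contained neither in $E_2=\langle\be,\bv\rangle$ nor in $E'_2=\langle\bv,\bn\rangle$. Each of them is spanned by a unique vector $\bn-z\bv-c\be$ with $c\ne0$. The two flags in the quotient by $L$ are given by the images of $\be$ and $\bv'$. As
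$$
\bv'\equiv f\cdot c\be+(\lambda+zf)\bv\pmod L,
$$
the basis $c\be,\bv$ identifies this quotient with $\Pi(f,\lambda+zf)$.

\smallskip

{\it Move} (P). Let $\be$ and $\be'$ span the first and the last summands. We take the planes $P$ with position $(\{2,4\},\{2,4\})$. The planes with $J(P)=\{2,4\}$ are those spanned by
$$
\bp_1=\bv+\alpha\be,\qquad\bp_2=\be'+\gamma\be+h\bn,
$$
where $\alpha,\gamma,h$ are uniquely determined. The equality $J'(P)=\{2,4\}$ means that
\begin{itemize}
\item $P\not\subset E'_3=\langle\be',\bv,\bn\rangle$, that is, $(\alpha,\gamma)\ne(0,0)$;
\item $\be'\notin P$, that is, $(\gamma,h)\ne(0,0)$;
\item $\bv'+g\be'\in P$ for some $g$, which is then unique.
\end{itemize}
Comparing the coefficients of $\bv$ and $\be'$, we see that the third condition reads
\begin{equation}\label{eq:P}
\bv'+g\be'=\lambda\bp_1+g\bp_2.
\end{equation}
It is equivalent to the equations $gh=f$ and $\lambda\alpha+g\gamma=0$. As $(\lambda,f)\ne(0,0)$, the first equation implies that $(\lambda,g)$ and $(\lambda,h)$ are nonzero. So the nonzero solutions of the second equation are $(\alpha,\gamma)=(cg,-c\lambda)$ with $c\ne0$, and for them $(\gamma,h)\ne(0,0)$. This gives the required bijection.

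The flags in $P$ are given by $\bp_1$ and $\bv'+g\be'$. By~\eqref{eq:P}, the basis $\bp_1,\bp_2$ identifies $P$ with $\Pi(\lambda,g)$. The flags in the quotient by $P$ are given by the images of $\be$ and $\be'$. As $\be'\equiv\lambda\cdot c\be-h\bn\pmod P$, the basis $c\be,-\bn$ identifies this quotient with $\Pi(\lambda,h)$.

\smallskip

{\it Move} (C). We mark the vectors of the two summands by subscripts $1$ and $2$. We take the pairs $L\subset H$, where $L$ has position $(\{3\},\{3\})$ and $H$ has position $(\{1,3,4\},\{1,3,4\})$. The line $L$ must lie in $E_3\cap E'_3=\langle\bv'_1,\bv_2\rangle$ and in neither summand. So it is spanned by $\bv'_1-c\bv_2$ for a unique $c\ne0$. The hyperplane $H$ must contain $\bv_1$ and $\bv'_2=\mu\bv_2+g\bn_2$, but neither summand. So, for a unique $d\ne0$, it is the kernel of the linear function $\eta$ with
$$
\eta(\bv_1)=0,\qquad\eta(\bn_1)=cd,\qquad\eta(\bv_2)=g,\qquad\eta(\bn_2)=-\mu.
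$$
As $\eta(\bv'_1-c\bv_2)=c(df-g)$, the inclusion $L\subset H$ is equivalent to $g=df$.

Suppose that it holds. The vectors $\bv_1$ and $\mu\bn_1+cd\,\bn_2$ lie in $H$ and are independent modulo $L$, and $\bn_1$ spans the quotient by $H$. The flags in $H/L$ are given by the images of $\bv_1$ and $\bv'_2$. Finally,
$$
c\bv'_2\equiv\mu\bv'_1+cg\,\bn_2=\lambda\mu\,\bv_1+f(\mu\bn_1+cd\,\bn_2)\pmod L.
$$
Thus $H/L$ is identified with $\Pi(\lambda\mu,f)$.

\smallskip

{\it Move} (T). A line has position $(\{1\},\{2\})$ if and only if it equals $\CC\bv$ and differs from $\CC\bv'$. There is one such line if $f\ne0$, and none otherwise.
\end{proof}

\begin{definition}
A {\it family} in $G$ consists of a stratum, a variety $Y$, and a morphism from $Y$ to the variety of ordered bases of $G$. We require that taking the spans of the initial segments of suitable lengths gives a bijection from $Y$ onto the stratum.
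\end{definition}

Each factor of a family has a basis depending on a point of $Y$. We say that a factor {\it is} a given ordered sum of lines and planes $\Pi(\lambda,f)$, where $\lambda$ and $f$ are regular functions on $Y$, if its basis identifies it with this sum at every point.

Suppose that a factor of a family is $G'\boxplus G_0\boxplus G''$, where $G_0$ is the space of one of the moves. We {\it apply the move} by refining $G_0$ as in Lemma~\ref{lemma:moves} and adding $G'$ and $G''$ to one of the new factors, on its left and right. We always use the top factor for (M) and (P) and the middle factor for (C). Move (T) will only be applied with $G'=G''=0$. By Lemmas~\ref{lemma:refine}, \ref{lemma:sum} and~\ref{lemma:moves}, the result is again a family. Its variety is obtained from $Y$ by adjoining the parameters of the move and imposing its condition.

\subsection{Bipartite graphs}
We now combine the moves.

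\begin{proof}[Proof of Theorem~\ref{theorem:universal}]
Let $I=I_0\sqcup I_1$ be a bipartition of $\Gamma$. We order $I$ so that $I_0$ precedes $I_1$ and write $\pi_i=\prod_{j\sim i}x_j$ for $i\in I$. The parameter $c$ of a move occurs in no condition and in no factor. So it only contributes a direct factor $\CC^\times$ to the variety, and we count these factors at the end.

{\it Step 1.} For $i\in I_0$, we take the space
$$
G_i=\CC^4=\CC\boxplus\CC\boxplus\Pi(0,1)
$$
with the chain $0\subset G_i$ and apply (M) with $z=x_i$. We get a family whose factors are a line and $\CC\boxplus\Pi(1,x_i)$.

{\it Step 2.} For $j\in I_1$ of degree $k$, we take the space
$$
G_j=\CC^{2k+4}=\CC^{k+2}\boxplus\Pi(0,1)\boxplus\CC^k.
$$
We apply (M) with $z=x_j$ and then (M) with $z=z_j$. The factors become two lines and
$$
\CC^k\boxplus\Pi(x_j,1+z_jx_j)\boxplus\CC^k.
$$
Next we apply (P) to the top factor $k$ times. This replaces it with planes $\Pi(x_j,g_{ij})$, which we label by the neighbours $i$ of $j$ in increasing order, followed by one more plane $\Pi(x_j,h_j)$. We apply (T) to this last plane. After the intermediate products are eliminated, the conditions are
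\begin{equation}\label{eq:j}
1+z_jx_j=h_j\prod_{i\sim j}g_{ij},\qquad h_j\ne0.
\end{equation}
The factors are now two lines, the planes $\Pi(x_j,g_{ij})$, and two more lines.

{\it Step 3.} The ordered sum of the spaces $G_i$ over all $i\in I$ is $\CC^{4a+2b}$. We add the families of Steps 1 and 2 by Lemma~\ref{lemma:sum}, interleaving their factors as follows. First come all the initial lines, one at a time. Then there is one place for each $i\in I_0$, in increasing order, where we put all the factors labelled by $i$. Last come all the final lines, one at a time. This keeps the order within each chain. The factor at the place of $i$ is
$$
\CC\boxplus\Pi(1,x_i)\boxplus\Pi(x_{j_1},g_{ij_1})\boxplus\cdots\boxplus\Pi(x_{j_k},g_{ij_k}),
$$
where $j_1<\cdots<j_k$ are the neighbours of $i$.

{\it Step 4.} In this factor, we apply (C) to the two leftmost planes until only one plane is left. This introduces parameters $d_{ij}\in\CC^\times$ and conditions
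\begin{equation}\label{eq:ij}
g_{ij}=d_{ij}x_i\qquad(j\sim i).
\end{equation}
Apart from lines, there remains the factor $\CC\boxplus\Pi(\pi_i,x_i)$. We apply (M) to it with $z=-x'_i$ and then apply (T). This imposes the condition
\begin{equation}\label{eq:i}
\pi_i-x_ix'_i\ne0.
\end{equation}

Having done Step 4 for every $i\in I_0$, we obtain a family of complete flags in $\CC^{4a+2b}$. Let us describe its variety $Y$. We eliminate the coordinates $g_{ij}$ by~\eqref{eq:ij}. For $j\in I_1$, we replace $h_j$ and $z_j$ with
$$
y_j=h_j\prod_{i\sim j}d_{ij}\in\CC^\times,\qquad x'_j=z_j/y_j.
$$
Then~\eqref{eq:j} takes the form $\pi_j-x_jx'_j=y_j^{-1}$. Eliminating $y_j$ leaves condition~\eqref{eq:i} for the vertex $j$. The other coordinates are free in $\CC^\times$. They are the $b$ parameters $d_{ij}$ and the parameters $c$ of the $2a$ moves (M), the $b$ moves (P) and the $b$ moves (C). Hence
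$$
Y\cong X_\Gamma\times(\CC^\times)^{2a+3b}.
$$

In particular, our stratum is nonempty, so it equals $\Rich_{u,w}$ for the permutations $u\le w$ determined by~\eqref{eq:rich}. We have a bijective morphism from the irreducible variety $Y$ onto the smooth variety $\Rich_{u,w}$. As the characteristic is zero, it is an isomorphism by Zariski's main theorem. Finally, Lemmas~\ref{lemma:refine} and~\ref{lemma:sum} give the positions explicitly at each step, so $u$ and $w$ are computed in polynomial time.
\end{proof}

\begin{example}
If $\Gamma$ is a single edge, the construction gives
$$
u=(2,7,6,4,1,3,9,5,8,10),\qquad w=(4,9,8,6,10,1,2,3,5,7).
$$
Here $\ell(w)-\ell(u)=25-14=11$ and $\widetilde R_{u,w}=q^{11}+2q^9$.
\end{example}

\begin{proof}[Proof of Corollary~\ref{cor:unimodal}]
At any point of $X_\Gamma$, the set $S=\{i\mid x_i=0\}$ is independent. The points with a given independent set $S$ of size $k$ form a variety $(\CC^\times)^{2a-2k}\times\CC^k$. Its coordinates are $x_i$ and $\pi_i-x_ix'_i$ for $i\notin S$, and $x'_i$ for $i\in S$. Let us compute the Hodge--Deligne polynomial of $\Rich_{u,w}$ from this partition and from Deodhar's. As the polynomials $q^k(q-1)^{d-2k}$ with $d=\ell(w)-\ell(u)$ are linearly independent, we get the first claim. The second follows from the theorem of Bhattacharyya and Kahn~\cite{BK} that the numbers of independent $k$-element sets of a bipartite graph need not form a unimodal sequence.
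\end{proof}

\section{Betti numbers of the varieties \texorpdfstring{$X_\Gamma$}{X}}\label{Betti}

Throughout this section, $K$ is the complex on $[n]$ with non-faces $\nu_1,\ldots,\nu_m$, and $\Bbbk$ is an arbitrary field.

\subsection{The graph}\label{The_graph}
We set
$$
t=9n+3,\qquad r=3(nt+2).
$$
Let $\Gamma$ be the bipartite graph with parts $[n]\times[t]$ and $[m]\times[r]$ in which $(i,k)$ is adjacent to $(j,l)$ if and only if $i\in\nu_j$. We denote the coordinates on $X_\Gamma$ by $x_{ik},x'_{ik}$ for the first part and by $y_{jl},y'_{jl}$ for the second. Then $X_\Gamma$ is defined by
$$
x_{ik}x'_{ik}\ne g_i,\qquad y_{jl}y'_{jl}\ne f_j,
$$
where
$$
f_j=\prod_{i\in\nu_j}\prod_{k=1}^tx_{ik},\qquad g_i=\prod_{j:\,i\in\nu_j}\prod_{l=1}^ry_{jl}.
$$
Let $Z$ be the closed subvariety of $\cA^{nt}$, with coordinates $x_{ik},x'_{ik}$, given by $f_1=\cdots=f_m=0$.

\subsection{The dominant subvariety}
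We first use the copies of the vertices of the second part.

\begin{lemma}\label{lemma:dominant}
$|\beta(X_\Gamma)-4^{mr}\beta(Z)|<\frac14\cdot4^{nt+mr}$.
\end{lemma}
\begin{proof}
Let $X_0\subset X_\Gamma$ be the closed subvariety where all $f_j$ vanish. On it, all $y_{jl}$ and $y'_{jl}$ are invertible, and hence so are all $g_i$. Replacing $x'_{ik}$ with $x'_{ik}/g_i$, we get $X_0\cong Z\times(\CC^\times)^{2mr}$. So $\beta(X_0)=4^{mr}\beta(Z)$.

We partition $X_\Gamma\setminus X_0$ according to the set $S=\{(i,k)\mid x_{ik}=0\}$. There are at most $2^{nt}$ parts. If they are listed by decreasing $|S|$, then their initial unions are closed in $X_\Gamma\setminus X_0$. On one part, each $f_j$ is either zero or invertible, and the number $s$ of invertible ones is positive. We use the following coordinates on this part:
\begin{itemize}
\item $(x_{ik},\,x_{ik}x'_{ik}-g_i)\in(\CC^\times)^2$ for $(i,k)\notin S$;
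\item $x'_{ik}\in\CC$ for $(i,k)\in S$;
\item $(y_{jl},y'_{jl})\in(\CC^\times)^2$ if $f_j=0$;
\item $(y_{jl},y'_{jl}/f_j)\in\cA$ if $f_j$ is invertible.
\end{itemize}
The only conditions not yet taken into account are $g_i\ne0$ for $(i,k)\in S$. They hold automatically, because in this case $f_j=0$ for all $j$ with $i\in\nu_j$. Thus the part is isomorphic to
$$
(\CC^\times)^{2(nt-|S|)}\times\CC^{|S|}\times(\CC^\times)^{2r(m-s)}\times\cA^{rs}.
$$
By~\eqref{eq:34}, its total Betti number is at most $4^{nt+mr}(3/4)^r$. As $(3/4)^3<1/2$, we obtain
$$
\beta(X_\Gamma\setminus X_0)\le2^{nt}(3/4)^r\,4^{nt+mr}<\tfrac14\cdot4^{nt+mr}.
$$
It remains to apply~\eqref{eq:les}.
\end{proof}

\subsection{A polyhedral product}
Let $Y=\cA^t$, and let $D\subset Y$ be given by $x_1\cdots x_t=0$. Then $Y\setminus D\cong(\CC^\times)^{2t}$ and
$$
Z=\big\{(p_1,\ldots,p_n)\in Y^n\;\big|\;\{i\mid p_i\notin D\}\in K\big\}.
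$$
So $Z$ is a polyhedral product in the sense of~\cite{BBCG}. The next proof uses a splitting on the level of chains, of the kind familiar from that theory.

\begin{lemma}\label{lemma:polyhedral}
$|\beta(Z)-4^{nt}\tilde\beta(K)|<\frac14\cdot4^{nt}$.
\end{lemma}
\begin{proof}
Choose a finite triangulation of a projective closure $\overline Y$ in which $\overline Y\setminus Y$ and $\overline D$ are subcomplexes. Let $C$ be the chain complex of the pair $(\overline Y,\overline Y\setminus Y)$ over $\Bbbk$. It is spanned by the open simplices contained in $Y$. Those contained in $D$ span a subcomplex $C'$. The complexes $C$ and $C/C'$ compute the Borel--Moore homology of $Y$ and $Y\setminus D$, which is dual to the cohomology with compact supports. So their homology has total dimension $3^t$ and $4^t$ respectively. The variety $Z$ is a closed union of product cells of $Y^n$. Its Borel--Moore homology is therefore computed by
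$$
C_K=\sum_{\sigma\in K}C^\sigma_1\otimes\cdots\otimes C^\sigma_n\subset C^{\otimes n},\qquad
C_i^\sigma=\begin{cases}C&\text{if }i\in\sigma,\\C'&\text{if }i\notin\sigma.\end{cases}
$$

We use the normal form of a filtered complex over a field~\cite{Barannikov}. It provides a homogeneous basis of $C$, containing a basis of $C'$, that splits $C$ into a direct sum of subcomplexes of three types:
\begin{enumerate}
\item[(a)] one basis vector, with zero differential;
\item[(b)] two basis vectors $e\mapsto e'$, where $e\notin C'$ and $e'\in C'$;
\item[(c)] two basis vectors $e\mapsto e'$, both in $C'$ or both outside $C'$.
\end{enumerate}
There are $3^t$ summands of type (a). Let $\gamma$ be the number of summands of type (b). The homology of $C/C'$ has one basis vector for each summand of type (b) and for each summand of type (a) outside $C'$. Hence
\begin{equation}\label{eq:gamma}
\gamma\le4^t\le\gamma+3^t.
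\end{equation}

The complex $C_K$ is spanned by the products $e_1\otimes\cdots\otimes e_n$ of basis vectors such that $\{i\mid e_i\notin C'\}\in K$. So it splits into subcomplexes indexed by the $n$-tuples of summands of $C$. If a tuple contains a summand of type (c), then its subcomplex has this summand as a tensor factor and is acyclic. If all the summands are of type (b), then the subcomplex is isomorphic to the augmented chain complex of $K$ with shifted degrees. There are $\gamma^n$ such tuples. Each of the remaining $(\gamma+3^t)^n-\gamma^n$ subcomplexes has dimension at most $2^n$. Thus $\beta(Z)$ lies in the interval
$$
\big[\gamma^n\tilde\beta(K),\;\gamma^n\tilde\beta(K)+\delta\big],\qquad\text{where }\delta=2^n\big((\gamma+3^t)^n-\gamma^n\big).
$$
By~\eqref{eq:gamma} and the inequality $\tilde\beta(K)\le2^n$, the number $4^{nt}\tilde\beta(K)$ lies in the same interval. Finally,
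$$
\delta\le2^n\,n\,3^t(2\cdot4^t)^{n-1}\le2^{3n-1}(3/4)^t\,4^{nt}<\tfrac14\cdot4^{nt}
$$
by the choice of $t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:betti}]
The graph $\Gamma$ of Section~\ref{The_graph} is built in polynomial time and does not depend on $\Bbbk$. By Lemmas~\ref{lemma:dominant} and~\ref{lemma:polyhedral},
$$
\big|4^{-nt-mr}\beta(X_\Gamma)-\tilde\beta(K)\big|<\tfrac12.
$$
Let $\Gamma$ have $a$ vertices and $b$ edges, and let $u,w$ be given by Theorem~\ref{theorem:universal}. Then $\beta(\Rich_{u,w})=2^{2a+3b}\beta(X_\Gamma)$, so we can take $c=2(nt+mr)+2a+3b$.
\end{proof}

\section{Proof of Theorem~\ref{theorem:main}}\label{Main}

\subsection{Products of simplices}
Let $D_1,\ldots,D_k$ be disjoint nonempty finite sets, and let $\Delta(D_i)$ be the simplex with vertex set $D_i$. The cells of $\Delta(D_1)\times\cdots\times\Delta(D_k)$ correspond to the subsets of $D_1\cup\cdots\cup D_k$ that meet every $D_i$. Given a list of nonempty {\it forbidden} subsets of this union, the cells containing no forbidden subset form a subcomplex $P$. The following device is similar to the encoding of Boolean formulas in~\cite{AS}.

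\begin{lemma}\label{lemma:product}
Add new vertices $*_1,\ldots,*_k$. Let $K$ be the simplicial complex whose non-faces are the forbidden subsets and the pairs $\{*_i,x\}$ with $x\in D_i$. Then $\widetilde H_{j+k-1}(K;\Bbbk)\cong H_j(P;\Bbbk)$ for all $j$.
\end{lemma}
\begin{proof}
Let $K_i$ consist of the faces of $K$ disjoint from $D_i$. Any intersection $K_{i_1}\cap\cdots\cap K_{i_s}$ is a cone with apex $*_{i_1}$. By the Mayer--Vietoris sequence, $K'=K_1\cup\cdots\cup K_k$ has zero reduced homology. A face outside $K'$ meets every $D_i$ and hence contains no $*_i$. So these faces are exactly the cells of $P$. A face $\sigma$ has dimension $|\sigma|-1$ as a simplex and $|\sigma|-k$ as a cell. Up to this shift and a change of signs of the basis vectors, the chain complex of $(K,K')$ and the cellular chain complex of $P$ are the same subcomplex of the tensor product of the chain complexes of the simplices $\Delta(D_i)$.
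\end{proof}

\subsection{Mapping tori}\label{Tori}
Let $l\ge2$, and let $P_\tau$, where $\tau\in\ZZ/2l\ZZ$, be subcomplexes of one product of simplices, given by forbidden subsets. Their {\it cyclic telescope} is
$$
T=\bigcup_\tau\Big(\{\tau\}\times P_\tau\;\cup\;[\tau,\tau+1]\times(P_\tau\cap P_{\tau+1})\Big),
$$
where the first coordinate runs over a $2l$-gon. It is given by a list of forbidden subsets of polynomial size. Indeed, we add the set $D_0=\ZZ/2l\ZZ$, forbid its pairs of non-adjacent elements, and forbid $\{\tau\}\cup\nu$ whenever $\nu$ is forbidden for $P_\tau$.

Suppose that $P_{2k-2}\subset P_{2k-1}\supset P_{2k}$ for all $k$, and that $P_{2k-1}$ has a deformation retraction onto $P_{2k}$. Restricting the retractions gives maps
\begin{equation}\label{eq:return}
P_0\to P_2\to\cdots\to P_{2l}=P_0.
\end{equation}
The part of $T$ over $[2k-2,2k]$ is homotopy equivalent, relative to its two ends, to the mapping cylinder of the $k$th map. Hence $T$ is homotopy equivalent to the mapping torus of the composition~\eqref{eq:return}.

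\begin{lemma}\label{lemma:circuit}
Given a Boolean circuit for a map $\phi:\{0,1\}^m\to\{0,1\}^m$, one can construct in polynomial time complexes $P_\tau$ as above with the following property. The complex $P_0$ is a finite set, and the periodic orbits of the composition~\eqref{eq:return} are in a length-preserving bijection with those of $\phi$.
\end{lemma}
\begin{proof}
We may assume that each gate has two arguments and that each output is a gate. Take one bit of memory for each input and each gate, say $n$ bits in all. Consider the program that evaluates the gates in order and then copies the outputs to the input bits. It consists of $l\ge2$ instructions of the form
$$
z_i:=g(z_j,z_{j'}),\qquad i\notin\{j,j'\}.
$$
Let $\Phi:\{0,1\}^n\to\{0,1\}^n$ be the map that it computes, and let $\pi$ be the projection to the input bits. Then $\Phi=\iota\circ\pi$ and $\phi=\pi\circ\iota$ for some map $\iota$. So $\pi$ and $\iota$ give a length-preserving bijection between the periodic orbits of $\Phi$ and $\phi$.

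We regard $[0,1]^n$ as a product of one-dimensional simplices. Let the $k$th instruction be as above. We define $P_{2k-1}$ to be the union of all the edges of the cube parallel to the $i$th axis. We define $P_{2k}$ to be the set of vertices with $z_i=g(z_j,z_{j'})$. Both are given by $O(n)$ forbidden subsets of size at most three. The complex $P_{2k-1}$ contains all the vertices of the cube, and hence contains $P_{2k-2}$. Its edges are disjoint, and each contains exactly one point of $P_{2k}$. So it has a deformation retraction onto $P_{2k}$, which acts on the vertices by the $k$th instruction. The composition~\eqref{eq:return} is therefore the restriction of $\Phi$ to $P_0$. This set contains the image of $\Phi$, and so it contains all the periodic points.
\end{proof}

The mapping torus of a self-map of a finite set is a graph. It is homotopy equivalent to a disjoint union of circles, one for each periodic orbit. Thus Lemmas~\ref{lemma:product} and~\ref{lemma:circuit} give the following.

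\begin{proposition}\label{prop:orbits}
Given a Boolean circuit for a map $\phi:\{0,1\}^m\to\{0,1\}^m$, one can construct in polynomial time a list of non-faces of a complex $K$ such that $\tilde\beta(K;\Bbbk)$ is twice the number of periodic orbits of $\phi$, for every field $\Bbbk$.
\end{proposition}

\subsection{The lower bound}
We apply this proposition to a Turing machine with a clock.

\begin{proof}[Proof of Theorem~\ref{theorem:main}{\rm(ii)}]
Fix a deterministic machine that decides $\mathcal L$ in polynomial space. On an input $\omega$, its configurations are encoded by words $\kappa\in\{0,1\}^s$, where $s$ is polynomial in $|\omega|$. Circuits that compute the next configuration $\kappa^+$ and recognize the accepting configurations can be built in polynomial time. Let $\kappa_0$ be the initial configuration. We put $\kappa^+=\kappa$ for halting configurations and for words that encode no configuration.

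Consider the pairs $(\kappa,\tau)$ with $0\le\tau<2^s$ and one more state $\bot$. We set $\phi(\bot)=\bot$ and
$$
\phi(\kappa,\tau)=
\begin{cases}
\bot&\text{if $\kappa$ is accepting},\\
(\kappa^+,\tau+1)&\text{if $\kappa$ is not accepting and }\tau<2^s-1,\\
(\kappa_0,0)&\text{otherwise}.
\end{cases}
$$
We encode the states by $2s+1$ bits and send all unused words to $\bot$. Any periodic orbit other than $\{\bot\}$ passes through $(\kappa_0,0)$. If the machine accepts, it does so in fewer than $2^s$ steps. Hence $(\kappa_0,0)$ is periodic if and only if $\omega\notin\mathcal L$. So $\phi$ has one periodic orbit if $\omega\in\mathcal L$ and two otherwise.

Now we apply Proposition~\ref{prop:orbits}, Theorem~\ref{theorem:betti} with $\Bbbk=\CC$, and Proposition~\ref{prop:ext}. They give, in polynomial time, permutations $u'\le w'$ in some $S_{N'}$ and an integer $c\ge0$ such that
$$
\omega\in\mathcal L\;\Rightarrow\;\ext(u',w')<\tfrac52\cdot2^c,\qquad
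\omega\notin\mathcal L\;\Rightarrow\;\ext(u',w')>\tfrac72\cdot2^c.
$$
Let $k=(5N')^{\lceil1/\epsilon\rceil}$, $N=kN'$ and $h=(3\cdot2^c)^k$. Let $u$ and $w$ be the block sums of $k$ copies of $u'$ and $w'$. By~\eqref{eq:block}, we have $\ext(u,w)=\ext(u',w')^k$. This number is less than $h$ if $\omega\in\mathcal L$. Otherwise it exceeds $(7/6)^kh>2^{k/5}h$. It remains to note that $k^\epsilon\ge5N'$, whence $k/5\ge k^{1-\epsilon}N'\ge N^{1-\epsilon}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:formula}]
Suppose that $\ext^i(u,w)$ lies in $\GapP$, and let $\mathcal L\in\PSPACE$. In the notation of Theorem~\ref{theorem:main}(ii), the function $\omega\mapsto h-\ext(u,w)$ lies in $\GapP$ and is positive exactly on $\mathcal L$. Hence $\mathcal L\in\PP$. The inclusion $\PP\subset\PSPACE$ holds unconditionally.
\end{proof}

\subsection{The upper bound}
This part uses only standard facts about linear algebra in small space.

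\begin{proof}[Proof of Theorem~\ref{theorem:main}{\rm(i)}]
By Proposition~\ref{prop:delorme}, we need the cohomology of the part of weight $-u\rho-\rho$ of the Chevalley--Eilenberg complex $\bigwedge^\bullet\mathfrak n^*\otimes M_w$. Fix a Chevalley basis of $\mathfrak{sl}_N$. The difference between the highest weight of $M_w$ and $-u\rho-\rho$ has height at most $N^3$. So our complex has a basis indexed by certain pairs, each consisting of a set of positive roots and a Poincar\'e--Birkhoff--Witt monomial of degree at most $N^3$. These pairs are words of polynomial length and can be recognized in polynomial time.

To find an entry of the differential, we must apply root vectors to monomials. We do this by repeatedly replacing an adjacent pair $xy$ that is out of order with $yx+[x,y]$, and then evaluating on the highest weight vector. Each replacement gives $O(N)$ terms, and in each term either the length or the number of inversions decreases. So the tree of replacements has polynomial depth, and its leaves contribute integers with polynomially many digits. Traversing it computes the entry in polynomial space.

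The rank of an integer matrix $A$ is determined by the characteristic polynomial of $A^{\mathsf T}\!A$. This polynomial is computable in uniform $\mathsf{NC}^2$, and hence in space $O(\log^2L)$ for inputs of length $L$, see~\cite{Cook}. For our matrices, $\log L$ is polynomial in $N$. We run this algorithm and recompute each input bit whenever it is requested. This gives the ranks of the differentials, and hence $\ext^i(u,w)$, in polynomial space.
\end{proof}

\subsection{Torsion}
To obtain torsion, we add a circle to the mapping torus.

\begin{proof}[Proof of Corollary~\ref{cor:torsion}]
If $\tilde\beta(K;\mathbb F_p)\ne\tilde\beta(K;\QQ)$, then the variety given by Theorem~\ref{theorem:betti} has different total Betti numbers over $\mathbb F_p$ and $\QQ$. By Poincar\'e duality and the universal coefficient theorem, $H^*(\Rich_{u,w};\ZZ)$ then has $p$-torsion. For $p=2$, we take a triangulation of the real projective plane. An odd prime $p$ divides $2^{p-1}-1$, so it remains to prove the second claim.

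On the integers with $\lceil\log_2q\rceil$ binary digits, let $\phi(z)=z+1$ for $z<q-1$ and $\phi(z)=0$ otherwise. This map has a single periodic orbit, of length $q$. Let $P_\tau$ be the complexes of Lemma~\ref{lemma:circuit}, and let $\Phi:P_0\to P_0$ be the composition~\eqref{eq:return}.

In a fixed large simplex, choose a triangulated M\"obius band $Q_1$ whose boundary $Q_0$ and central circle $Q_2$ are subcomplexes. Choose also a triangulated annulus $Q_3$ with boundary $Q_2\sqcup Q_0$, and set $Q_\tau=Q_0$ for $4\le\tau\le2l$. For these complexes, the composition~\eqref{eq:return} is a map $\psi:Q_0\to Q_0$ of degree $\pm2$. We attach the annulus so that the degree is $2$.

By Section~\ref{Tori}, the cyclic telescope $T$ of the complexes $P_\tau\times Q_\tau$ is homotopy equivalent to the mapping torus of $\Phi\times\psi$. On $H_0(P_0\times Q_0)$ this map acts by $\Phi_*$, and on $H_1(P_0\times Q_0)\cong H_0(P_0)$ it acts by $2\Phi_*$. We have $\det(1-2\Phi_*)=1-2^q$. The exact sequence of a mapping torus now shows that the total Betti number of $T$ is $2$ over $\QQ$ and is greater than $2$ over $\mathbb F_p$ for each prime $p$ dividing $2^q-1$. The complex $T$ is described by forbidden subsets in time polynomial in $\log q$. It remains to apply Lemma~\ref{lemma:product} and Theorem~\ref{theorem:betti}.
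\end{proof}

\end{document}
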